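\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[british]{babel}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\In}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\Deg}{\operatorname{Deg}}

\title{A short proof of the existence of hypergraph $F$-designs}
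\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Glock, K\"uhn, Lo and Osthus proved that, for every $r$-uniform hypergraph $F$, divisibility is the only obstruction to finding an $F$-design in a large quasirandom $r$-uniform hypergraph. We give a short proof of their theorem, under weaker hypotheses. Apart from concentration inequalities, the only result we quote is a standard form of the R\"odl nibble. The absorber comes from two arguments: a majority vote, which shows that a sparse random set of copies of $F$ generates every divisible leftover, and one explicit trade over a finite field. The same proof applies to hypergraphs of large minimum degree.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
An \emph{$r$-graph} is a hypergraph whose edges all have size $r$. Let $F$ and $G$ be $r$-graphs, where $F$ has at least one edge and may have isolated vertices. A set of distinct copies of $F$ in $G$ is an \emph{$(F,\lambda)$-design of $G$} if it covers each edge of $G$ exactly $\lambda$ times. For $\lambda=1$ one speaks of an \emph{$F$-decomposition}.

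The study of designs in complete hypergraphs begins with Kirkman~\cite{Ki}, who dealt with triangles. Wilson~\cite{W75} settled the case of graphs, R\"odl~\cite{Ro} found approximate decompositions for all $r$, and Keevash~\cite{K1} proved that designs exist when $F$ is a clique. Arbitrary $F$ were first treated by Glock, K\"uhn, Lo and Osthus~\cite{GKLO} (see~\cite{GKLO2} for the published version), and then by Keevash~\cite{K2}. Both proofs are long.

For cliques, shorter arguments have since been found. Delcourt and Postle~\cite{DP} introduced refined absorption, and Delcourt, Kelly and Postle~\cite{DKP} gave a short construction of the absorbers it needs. The shortest proof that we know of is due to Keevash~\cite{K3}. It is written for clique decompositions of complete hypergraphs, with the remark that the method extends further. Here we simplify the absorber, which is the hard part of all these proofs, and obtain the theorem of~\cite{GKLO} in full.

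\subsection{\texorpdfstring{$F$}{F}-designs in quasirandom hypergraphs}
Write $\deg_G(S)$ for the number of edges of $G$ containing a set $S$, and let $\Deg(F)_i$ be the greatest common divisor of the numbers $\deg_F(S)$ with $|S|=i$. If $G$ has an $(F,\lambda)$-design, then $\Deg(F)_{|S|}$ divides $\lambda\deg_G(S)$ whenever $|S|<r$. An $r$-graph with this property is called \emph{$(F,\lambda)$-divisible}.

For an $(r-1)$-set $S$, let $G(S)$ be the set of vertices $v$ for which $S\cup\{v\}$ is an edge. An $n$-vertex $r$-graph $G$ is \emph{$(c,h,p)$-typical} if $|G(S_1)\cap\dots\cap G(S_m)|=(1\pm c)p^mn$ for all $m\le h$ and all distinct $(r-1)$-sets $S_1,\dots,S_m$. Throughout the paper, $f>r\ge1$ are integers and
\[
K:=\binom{f+r}{r},\qquad h:=2^rK^2 .
\]

\begin{theorem}[Typical hypergraphs]\label{thm:typical}
Given $f>r\ge 1$ and $p\in(0,1]$, there are $n_0$ and $\gamma>0$ with the following property. Let $F$ be an $r$-graph on $f$ vertices, and let $n\ge n_0$, $c\le p^K/(8h)$ and $1\le\lambda\le\gamma n^{f-r}$. Then every $(F,\lambda)$-divisible $(c,h,p)$-typical $r$-graph on $n$ vertices has an $(F,\lambda)$-design.
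\end{theorem}

This contains \cite[Theorem~1.1]{GKLO}, which assumes that $\lambda\le\gamma n$ and that $G$ is $(c,h',p)$-typical, where
\[
q=2f\cdot f!,\qquad h'=2^r\binom{q+r}{r},\qquad c\le 0.9(p/2)^{h'}/(q^r4^q).
\]
Indeed, $f^2+2f\le q$ gives $K^2=\prod_{i=1}^r(1+f/i)^2\le\prod_{i=1}^r(1+q/i)=\binom{q+r}{r}$. Hence $h\le h'$ and $c\le p^K2^{-h}/8\le p^K/(8h)$.

\subsection{\texorpdfstring{$F$}{F}-designs in hypergraphs of large minimum degree}
Let $\delta(G)$ be the minimum of $\deg_G(S)$ over all $(r-1)$-sets $S$. Our proof also gives the following.

\begin{theorem}[Large minimum degree]\label{thm:mindeg}
Given $f>r\ge1$, there are $n_0$ and $\gamma>0$ with the following property. Let $F$ be an $r$-graph on $f$ vertices, and let $n\ge n_0$ and $1\le\lambda\le\gamma n^{f-r}$. Then every $(F,\lambda)$-divisible $r$-graph $G$ on $n$ vertices with $\delta(G)\ge(1-\frac1{4h})n$ has an $(F,\lambda)$-design.
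\end{theorem}

In \cite[Theorem~1.4]{GKLO} this is proved for $\lambda=1$ and for so-called weakly regular $F$, with $3\cdot14^rf^{2r}/r!$ in place of $4h$. That number is at least $4h$, because $K\le(2f)^r/r!$. We do not revisit the results of~\cite{GKLO} on supercomplexes and on near-optimal packings.

\subsection{Outline of the paper}
Both theorems follow from Theorem~\ref{thm:main}, whose proof uses the one-step scheme of Delcourt and Postle~\cite{DP}. We set aside a sparse random $R\In G$, and a sparse \emph{absorber} $A\supseteq R$ which has an $F$-decomposition after the deletion of any divisible $J\In R$. The nibble covers almost all of $G-A$ (Section~\ref{sec:nibble}). The remaining edges of $G-A$ are covered greedily, using some $J\In R$, and then we decompose $A-J$. For larger $\lambda$ there are $\lambda$ rounds, and each round but the last finishes by borrowing a few edges from the next one (Section~\ref{sec:proofs}). As in~\cite{K3}, the absorber is built in two stages. The simplifications lie in these stages.

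In Section~\ref{sec:integral} we find a sparse set of copies of $F$ whose integer span contains all divisible $J\In R$. From Keevash~\cite{K3}, who follows Keevash, Sah and Sawhney~\cite{KSS}, we take the idea of working modulo a constant inside several sparse random $r$-graphs, where few generators suffice to span most copies. In~\cite{K3} the other copies are reached through clique exchanges. We use a majority vote instead, in the manner of the linearity test of Blum, Luby and Rubinfeld~\cite{BLR}.

In Section~\ref{sec:absorbers} we turn signed decompositions into true ones. We represent each edge by a copy of $F$ with that edge removed, as with the operator $\nabla$ of~\cite{GKLO} and the anti-edges of~\cite{DP,Po}. It then remains to absorb one bounded configuration, which we call a flower. For cliques this is done in~\cite{DKP,K3} by gluing many algebraic gadgets together. For general $F$ there is the further problem that an edge can play different roles in different copies. A single trade solves both problems. It combines the polynomial designs used in~\cite{K3} with the `block spreading' idea of Wilson~\cite{W74} and Blanchard~\cite{Bl}.

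In particular, we need no induction on $r$, no vortices and no reduction to weakly regular $F$. Nor do we need the splitting and elimination steps of~\cite{K3}.

\section{Notation}\label{sec:notation}

Fix an $r$-graph $F$ on $f$ vertices and a set $V$ of $n$ vertices, where $n$ is sufficiently large. Put
\[
k:=|F|,\qquad s:=\binom fr,\qquad \zeta:=\frac1{200fs^2},\qquad \theta:=n^{-\zeta/(2s)},\qquad M:=\theta^{-1/(10k)} .
\]
Here $|F|$ is the number of edges of $F$. Note that $\theta^s\ge n^{-1/4}$, and that $M$ is a small positive power of $n$.

We identify an $r$-graph whose vertices lie in $V$ with its indicator vector in $\bZ^{\binom Vr}$, and an $r$-set with the corresponding unit vector. So sums of $r$-graphs count multiplicities. Deleting edges does not change the vertex set. For a vector $J$ let $\deg_J(S):=\sum_{e\supseteq S}J_e$. If $J\ge0$, let $\Delta(J)$ be the maximum of $\deg_J(S)$ over all $(r-1)$-sets $S$.

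A \emph{copy} is a copy of $F$ with vertices in $V$; it need not lie in $G$. We call $J$ \emph{divisible} if $\Deg(F)_{|S|}$ divides $\deg_J(S)$ whenever $|S|<r$. The divisible vectors form a group which contains all copies. An $r$-graph is \emph{decomposable} if it has an $F$-decomposition. An \emph{$m$-clique} of $G$ is an $m$-set all of whose $r$-subsets are edges of $G$. A \emph{$\theta$-random} $r$-graph contains each $r$-subset of $V$ independently with probability $\theta$.

The notation $a\ll b$ means that $a>0$ is sufficiently small in terms of $b$. Constants implied by $O$, $\Omega$ and $\Theta$ depend only on $f$ and on the parameter $\xi$ defined below. An event holds \emph{whp} if it fails with probability at most $\exp(-n^{\Omega(1)})$. We take union bounds over polynomially many such events without comment.

\section{The main decomposition theorem}\label{sec:main}

We use two properties of $G$. The first lets us embed bounded configurations. The second is a version of the regularity and density conditions of~\cite{GKLO}, and is needed only for the nibble.

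\begin{defin}[host]
An $r$-graph $G$ on $V$ is a \emph{$\xi$-host} if the following hold.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} $|G(S_1)\cap\dots\cap G(S_h)|\ge\xi n$ for all $(r-1)$-sets $S_1,\dots,S_h$, not necessarily distinct.
\item\label{H2} There are $d,\sigma\in[\xi,1]$ such that every edge of $G$ lies in $(d\pm2^{-r-1}r!\,\sigma)n^{f-r}$ $f$-cliques and in at least $\sigma n^f$ $(f+r)$-cliques of $G$.
\end{enumerate}
\end{defin}

\begin{theorem}[Main decomposition theorem]\label{thm:main}
Let $1/n\ll\gamma\ll\xi,1/f$ and $1\le\lambda\le\gamma n^{f-r}$. If $G$ is a $\xi$-host and $\lambda G$ is divisible, then $G$ has an $(F,\lambda)$-design.
\end{theorem}

Two cases are trivial. If $k=1$, we extend each edge of $G$ by $\lambda$ different sets of $f-r$ isolated vertices. If $f=k=2$, then $r=1$ and we need a $\lambda$-regular graph on $|G|$ points. One exists because $\lambda|G|$ is even and $|G|\ge\xi n>\lambda$. So in the proof of Theorem~\ref{thm:main} we assume that $k\ge2$ and $f\ge3$. Then $s\ge3$.

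\section{Tools}\label{sec:tools}

\subsection{Basic tools}

\begin{fact}\label{fact:count}
Let $b$ be an $r$-set.
\begin{enumerate}[label=\rm(\roman*)]
\item\label{count1} If $H$ is an $r$-graph with $\Delta(H)\le\eta n$ and $m\le f+r$, then $O(\eta n^{m-r})$ $m$-sets contain both $b$ and an edge of $H$ other than $b$.
\item\label{count2} If $\cU$ is a family of $f$-sets and each $r$-set lies in at most $\eta n^{f-r}$ of them, then $O(\eta n^f)$ $(f+r)$-sets contain both $b$ and a member of $\cU$.
\item\label{count3} If $G$ is a $\xi$-host, then $b$ lies in $\Omega(n^{f-r})$ $f$-sets $Y$ with $\binom Yr-b\In G$.
\end{enumerate}
\end{fact}

\begin{proof}
For $U\subsetneq b$, at most $\eta n^{r-|U|}$ edges of $H$ meet $b$ in $U$, and each leaves $m-2r+|U|$ vertices to be chosen. For $U\In b$, at most $\eta n^{f-|U|}$ members of $\cU$ meet $b$ in $U$, and each leaves $|U|$ vertices to be chosen. For~\ref{count3}, choose the vertices of $Y\sm b$ one at a time using~\ref{H1}.
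\end{proof}

\subsection{Probabilistic tools}
We use the following standard bounds for a sum $X$ of random variables $X_i\in[0,1]$, and refer to both as Chernoff's bound. If the $X_i$ are independent, $\ex X\le\mu$ and $0\le\eps\le1$, then $\pr(|X-\ex X|\ge\eps\mu)\le2e^{-\eps^2\mu/3}$. If the $X_i$ are revealed in turn and their conditional expectations given the past always sum to at most $\mu$, then $\pr(X\ge2\mu)\le e^{-\mu/3}$.

We also use McDiarmid's inequality~\cite{McD}. If $X$ is a function of independent random variables, and changing the $i$th changes $X$ by at most $c_i$, then $\pr(|X-\ex X|\ge a)\le2\exp(-2a^2/\sum_ic_i^2)$.

\begin{lemma}\label{lem:conc}
Let $b$ be an $r$-set and let $\cY$ be a family of $r$-graphs, each with $m$ edges, none of which is $b$. Suppose that the vertex set of each member is an $f$-set containing $b$, and that each such $f$-set occurs $O(1)$ times. Then whp a $\theta$-random $r$-graph contains $\theta^m|\cY|\pm n^{f-r-1/3}$ members of $\cY$.
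\end{lemma}

\begin{proof}
For $i\ge1$ there are $O(n^i)$ $r$-sets with exactly $i$ vertices outside $b$, and each is an edge of $O(n^{f-r-i})$ members. So McDiarmid's inequality applies with $\sum c_i^2=O(n^{2(f-r)-1})$.
\end{proof}

\subsection{Rooted embeddings}
Let $H$ be an $r$-graph with at least one edge and $V(H)\In V$. An \emph{extension of $H$} is an $r$-graph $E$ with $V(H)\In V(E)\In V$ such that every edge of $E$ meets $V(H)$ in a proper subset of an edge of $H$. The vertices in $V(E)\sm V(H)$ are called \emph{new}. Every edge of $E$ contains a new vertex. The next lemma is the usual random greedy argument (cf.~\cite{K1,K3}).

\begin{lemma}\label{lem:greedy}
Let $\alpha\le1$ and $n^{-1/2}\le\eta\le\alpha^2/\log n$. Let $Z,H_1,\dots,H_m$ be $r$-graphs with $\Delta(Z+\sum_jH_j)\le\eta n$. For each $j$, let $\cE_j$ be a set of at least $\alpha n^{w_j}$ extensions of $H_j$, each with $w_j$ new vertices and $O(1)$ vertices in total. Then there are $E_j\in\cE_j$ such that $Z,E_1,\dots,E_m$ are pairwise edge-disjoint and $\Delta(\sum_jE_j)=O(\eta n/\alpha)$.
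\end{lemma}

\begin{proof}
Let $C$ be a large constant. Choose $E_1,E_2,\dots$ in turn, uniformly among the members of $\cE_j$ which are edge-disjoint from $Z$ and from the earlier choices. Stop if the maximum degree of their union exceeds $C\eta n/\alpha$. As every edge of an extension has a new vertex, at most $O(C\eta n^{w_j}/\alpha)\le|\cE_j|/2$ members of $\cE_j$ are excluded at any step that we carry out.

Fix an $(r-1)$-set $S$. If $\deg_{E_j}(S)>0$, then $U:=S\cap V(H_j)$ lies in an edge of $H_j$ and all vertices of $S\sm U$ are new in $E_j$. Given the past, the latter has probability $O(n^{|U|-r+1}/\alpha)$. Each $U\In S$ lies in an edge of $H_j$ for at most $\eta n^{r-|U|}$ indices $j$. So the conditional expectations of the bounded variables $\deg_{E_j}(S)$ sum to $O(\eta n/\alpha)$, with a constant that does not depend on $C$. By Chernoff's bound, whp the degree bound is never exceeded.
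\end{proof}

\section{Approximate \texorpdfstring{$F$}{F}-decompositions}\label{sec:nibble}

We quote the nibble in the following form. The codegree of two vertices is the number of edges containing both, and $\omega(\cM):=\sum_{x\in\cM}\omega(x)$.

\begin{theorem}[Ehard, Glock and Joos~{\cite[Theorem~1.2]{EGJ}}]\label{thm:EGJ}
Let $\delta\in(0,1)$, $s\ge2$ and $\eps:=\delta/(50s^2)$, and let $D$ be sufficiently large. Let $\cH$ be an $s$-graph with degrees at most $D$, codegrees at most $D^{1-\delta}$ and at most $\exp(D^{\eps^2})$ edges. Suppose we are given at most $\exp(D^{\eps^2})$ functions $\omega\colon E(\cH)\to[0,\infty)$, each satisfying $\omega(E(\cH))\ge D^{1+\delta}\max\omega$. Then $\cH$ has a matching $\cM$ with $\omega(\cM)=(1\pm D^{-\eps})\,\omega(E(\cH))/D$ for each given $\omega$.
\end{theorem}

Before applying it, we make the cliques of $G$ regular by local changes of weight. This is the boosting method of~\cite{BKLMO,GKLO2}.

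\begin{lemma}[Nibble lemma]\label{lem:nibble}
Let $1/n\ll\nu\ll\xi,1/f$. Let $G$ be a $\xi$-host and let $G'\In G$ satisfy $\Delta(G-G')\le\nu n$. Let $\cU$ be a family of $f$-sets such that each $r$-set lies in at most $\nu n^{f-r}$ of them. Then there is a set of edge-disjoint copies in $G'$ such that
\begin{enumerate}[label=\rm(\roman*)]
\item\label{nib1} the uncovered edges of $G'$ form an $r$-graph $L$ with $\Delta(L)\le n^{1-\zeta}$;
\item\label{nib2} the vertex sets of the copies are distinct and not in $\cU$, and each $r$-set lies in at most $s+1$ of them.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: Boosting.}
Let $X$ be an $(f+r)$-set and $e\in\binom Xr$. Define $\psi_{e,X}\colon\binom Xf\to\mathbb R$ by spreading, for each $0\le i\le r$, a total weight of $(-1)^{r-i}\binom ri\frac{f-r}{f-i}$ evenly over the $f$-sets which meet $e$ in exactly $i$ vertices. Let every $r$-set receive the sum of the weights of the $f$-sets containing it. The $r$-subsets of $X$ which meet $e$ in exactly $j$ vertices then receive equal shares of
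\[
\sum_{i=0}^r(-1)^{r-i}\binom ri\cdot\frac{f-r}{f-i}\binom ij\binom{f-i}{r-j}.
\]
For $j=r$ this is $1$. For $j<r$ it is an $r$th difference of a polynomial in $i$ of degree $r-1$, so it is $0$. Thus $e$ receives $1$ and all other $r$-sets receive $0$. Since $X$ has equally many $r$-subsets and $f$-subsets, symmetry gives, for every $Y\in\binom Xf$ and $e\in\binom Xr$,
\begin{equation}\label{eq:psi}
\sum_{e'\in\binom Xr}|\psi_{e',X}(Y)|=\sum_{Y'\in\binom Xf}|\psi_{e,X}(Y')|\le2^r.
\end{equation}

Let $\cY$ be the set of $f$-cliques of $G'$ which are not in $\cU$. For $e\in G'$, let $y_e$ be the number of members of $\cY$ containing $e$, and let $\cX_e$ be the set of $(f+r)$-sets containing $e$ whose $f$-subsets all lie in $\cY$. By~\ref{H2} and Fact~\ref{fact:count},
\[
|y_e-dn^{f-r}|\le(2^{-r-1}r!\,\sigma+O(\nu))n^{f-r}\qquad\text{and}\qquad|\cX_e|\ge(\sigma-O(\nu))n^f .
\]
For $Y\in\cY$ put
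\[
\phi(Y):=1+\sum_{e\in G'}\frac{dn^{f-r}-y_e}{|\cX_e|}\sum_{X\in\cX_e,\ X\supseteq Y}\psi_{e,X}(Y).
\]
Then $\sum_{Y\supseteq e}\phi(Y)=dn^{f-r}$ for every $e\in G'$. Each $Y$ lies in at most $n^r/r!$ sets $X$, so~\eqref{eq:psi} gives $|\phi(Y)-1|\le1/2+O(\nu)\le1$.

\emph{Step 2: The matching.}
We define a random $s$-graph $\cH$ on $\binom Vr\times\{0,\dots,s\}$. Keep each $Y\in\cY$ independently with probability $\phi(Y)/2$. For each kept $Y$, choose a copy $Q_Y$ on $Y$ and an index $i\in\{1,\dots,s\}$ uniformly at random, and add to $\cH$ the edge
\[
\{(e,0):e\in Q_Y\}\cup\{(e,i):e\in\tbinom Yr-Q_Y\}.
\]
Every matching in $\cH$ gives edge-disjoint copies satisfying~\ref{nib2}.

For $e\in G'$, the expected degree of $(e,0)$ is $D_0:=kdn^{f-r}/(2s)$, and no vertex has larger expected degree. By Chernoff's bound we can fix $\cH$ so that all degrees are at most $D:=(1+n^{-1/3})D_0$, and those of the $(e,0)$ with $e\in G'$ are at least $(1-2n^{-1/3})D$. All codegrees are at most $n^{f-r-1}$.

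For an $(r-1)$-set $S$, let $\omega_S$ give the weight $\deg_{Q_Y}(S)\le k$ to the edge of $\cH$ coming from $Y$. Then $\omega_S(E(\cH))\ge(1-2n^{-1/3})D\deg_{G'}(S)=\Omega(nD)$, by~\ref{H1}. Let $\delta:=1/(2f)$. As $D=\Theta(n^{f-r})$ and $D^\delta=O(n^{1/2})$, Theorem~\ref{thm:EGJ} applies, with $\eps=2\zeta$. The resulting copies leave at most $(D^{-2\zeta}+2n^{-1/3})n\le n^{1-\zeta}$ edges uncovered at each $S$.
\end{proof}

\section{Integral decompositions}\label{sec:integral}

\subsection{Divisibility}
The following lemma is due to Graver and Jurkat~\cite{GJ} and Wilson~\cite{W73} for cliques, and to Wilson~\cite{W99} in general. We include the classical argument with octahedra.

\begin{lemma}\label{lem:integral}
If $X\In V$ and $|X|\ge f+r$, then every divisible $J\in\bZ^{\binom Xr}$ is an integer combination of copies with vertices in $X$.
\end{lemma}

\begin{proof}
Call $U\in\bZ^{\binom Xi}$ \emph{null} if $\deg_U(S)=0$ whenever $|S|<i$. Given distinct vertices $x_1,y_1,\dots,x_i,y_i$, expand $(x_1-y_1)\cdots(x_i-y_i)$ and read each monomial as an $i$-set. The result is a null vector, called an \emph{octahedron}.

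We first show, by induction on $|X|$ for all sets $X$ and all $i$, that every null vector $U$ is an integer combination of octahedra. This is clear if $i=0$. If $|X|<2i$, then inclusion--exclusion gives $U_S=\sum_{S'\In X\sm S}(-1)^{|S'|}\deg_U(S')=0$ for every $i$-set $S$. Otherwise pick $x\in X$. The vector $S\mapsto U_{S\cup\{x\}}$ on the $(i-1)$-subsets of $X\sm\{x\}$ is null, so it is an integer combination of octahedra. Each of these misses some $y\in X\sm\{x\}$. Multiply it by $x-y$ and subtract the corresponding combination from $U$. What remains is a null vector on $X\sm\{x\}$, and induction applies.

Now let $0\le i\le r$ and suppose that $\deg_J(S)=0$ whenever $|S|<i$. By double counting, the degrees of the $i$-sets in $J$ form a null vector. Its entries are multiples of $\Deg(F)_i$, where $\Deg(F)_r=1$.

Take an octahedron as above and an $i$-set $S^*=\{v_1,\dots,v_i\}\In V(F)$. Embed $V(F)\sm S^*$ in $X$ away from the octahedron, and send each $v_j$ to $x_j$ or $y_j$. Add up these $2^i$ copies, with sign $-1$ when an odd number of the $y_j$ are used. In this sum, a set which misses some pair $\{x_j,y_j\}$ has degree $0$. Hence sets of size less than $i$ have degree $0$, and the degrees of the $i$-sets form $\deg_F(S^*)$ times the octahedron. Combining different $S^*$, we can replace this factor by $\Deg(F)_i$. So by subtracting copies from $J$, which preserves divisibility, we can make all degrees of sets of size at most $i$ vanish. Doing this for $i=0,\dots,r$ leaves $J=0$.
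\end{proof}

Let $N:=k!$. For every $r$-set $e$ the vector $Ne$ is divisible. Hence
\begin{equation}\label{eq:decode}
\begin{gathered}
\text{for every $(f+r)$-set $X\supseteq e$, the vector $Ne$ is an integer combination}\\
\text{of copies in $X$, with coefficients of size $O(1)$.}
\end{gathered}
\end{equation}

\subsection{Sparse generating sets}

\begin{lemma}[Generating lemma]\label{lem:generate}
Let $R$ be an $r$-graph on $V$ with $\Delta(R)\le2\theta n$. Then there is a set $\cQ$ of copies such that
\begin{enumerate}[label=\rm(\roman*)]
\item\label{gen1} each $r$-set is an edge of $O(M)$ members of $\cQ$, and $\Delta(\bigcup\cQ)=O(M\theta n)$;
\item\label{gen2} every divisible $J\In R$ equals $\sum_{Q\in\cQ}\Phi_QQ$ for some integers $\Phi_Q$ with $|\Phi_Q|=O(M)$.
\end{enumerate}
\end{lemma}

The idea is to look for a homomorphism on $\bZ^{\binom Vr}$ which kills every copy, but which on $R$ is just reduction modulo the span of $\cQ$. We construct several random maps which nearly have these properties, and let them vote. The maps take values in small groups, so the following observation will apply.

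\begin{fact}\label{fact:rank}
Let $v_1,\dots,v_m$ be elements of a finite abelian group $\Gamma$, and select each index independently with probability $\pi$. The expected number of $j$ for which $v_j$ is not generated by the selected elements is at most $\pi^{-1}\log_2|\Gamma|$.
\end{fact}

\begin{proof}
Call $j$ \emph{fresh} if $v_j$ is not generated by the selected $v_i$ with $i<j$. This event is independent of whether $j$ is selected. Each selected fresh index at least doubles the subgroup generated so far, so there are at most $\log_2|\Gamma|$ of them. Hence the expected number of fresh indices is at most $\pi^{-1}\log_2|\Gamma|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:generate}]
Fix an integer $\ell=O(1)$ with $M^\ell\ge n^{f+1}$, and call $1,\dots,4\ell$ \emph{colours}. Independently for each colour $i$, take a $\theta$-random $r$-graph $B_i$. Then, independently for each $r$-set $e$, choose $P_i(e)$ uniformly among the copies $P$ with $e\in P$ and $P-e\In B_i$, and put
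\[
\rho_i(e):=e-P_i(e).
\]
If there is no such copy, put $\rho_i(e):=0$. In both cases $\rho_i(e)$ is supported on $B_i$.

Consider all triples $(I,Q,\chi)$, where $I$ is a set of two colours, $Q$ is a copy, and $\chi$ maps the edges of $Q$ to $I$. The \emph{vector} of such a triple is $\sum_{e\in Q}\rho_{\chi(e)}(e)$. Select each triple with probability $\pi:=M\theta n^{r-f}$, independently of all other choices. Let $R'$ be the union of $R$ and the copies in the selected triples. Let $\cQ_0$ consist of these copies and of all $P_i(e)$ with $e\in R'$.

\emph{Step 1: Whp all $P_i(e)$ exist and $\cQ_0$ satisfies~\ref{gen1}.}
By Chernoff's bound, whp each $r$-set is an edge of the copy in at most $2M$ selected triples, $\Delta(R')=O(M\theta n)$, and $\Delta(B_i)\le2\theta n$ for all $i$. This gives the bound on $\Delta(\bigcup\cQ_0)$.

Condition on the selection, and fix a colour $i$ and an $r$-set $b$. By Fact~\ref{fact:count}\ref{count1}, there are $O(M\theta n^{f-r})$ pairs $(e,P)$ such that $e\in R'\sm\{b\}$ and $P$ is a copy having both $b$ and $e$ as edges. By Lemma~\ref{lem:conc}, whp $O(M\theta^{k-1}n^{f-r})$ of them satisfy $P-e-b\In B_i$, and there are $\Omega(\theta^{k-1}n^{f-r})$ choices for every $P_i(e)$. Given such a $B_i$, the number of $e\in R'$ with $b\in P_i(e)$ is a sum of independent indicators with mean $O(M)$. So whp it is $O(M)$.

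\emph{Step 2: Few pairs of colours fail.}
Let $\Lambda_I$ be the group generated by $N\bZ^{\binom Vr}$ and the vectors of the selected triples with first entry $I$. Call $I$ \emph{bad for $Q$} if the vector of some triple $(I,Q,\chi)$ is not in $\Lambda_I$.

Let $I=\{i,j\}$. Modulo $N$, all vectors of triples with first entry $I$ lie in a group of order $N^{|B_i\cup B_j|}$. By Fact~\ref{fact:rank}, the expected number of copies for which $I$ is bad is $O(\theta n^r/\pi)=O(n^f/M)$. The distribution of our random choices is invariant under permutations of $V$, and these act transitively on the $\Omega(n^f)$ copies. So for \emph{every} copy $Q$,
\[
\pr(I\text{ is bad for }Q)=O(1/M).
\]
These events are independent for pairwise disjoint sets $I$. Thus the probability that some copy has $\ell$ disjoint bad pairs is $O(n^fM^{-\ell})=o(1)$.

Fix an outcome in which this does not happen and Step~1 succeeds. For each $Q$, delete the colours in a maximal family of disjoint bad pairs. This leaves a set $C_Q$ of more than half of the colours, containing no pair that is bad for $Q$.

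\emph{Step 3: The vote.}
Let $\Lambda$ be the group generated by $\cQ_0$ and $N\bZ^{\binom Vr}$, and write $\equiv$ for congruence modulo $\Lambda$. The vector of a selected triple is $Q-\sum_{e\in Q}P_{\chi(e)}(e)\in\Lambda$, so $\Lambda_I\In\Lambda$ for all $I$.

Let $Q$ be any copy and let $i,j\in C_Q$ be distinct. Taking $\chi$ to be constant, and then changing its value on one edge, we get
\begin{equation}\label{eq:vote}
\sum_{e\in Q}\rho_i(e)\equiv0\qquad\text{and}\qquad\rho_i(e)\equiv\rho_j(e)\quad\text{for all }e\in Q.
\end{equation}
Every $r$-set $e$ is an edge of some copy. So there is a class $\rho(e)\in\bZ^{\binom Vr}/\Lambda$ which contains $\rho_i(e)$ for more than half of the colours $i$, and this class is unique. Extend $\rho$ linearly to $\bZ^{\binom Vr}$.

By~\eqref{eq:vote}, $\rho(Q)=0$ for every copy $Q$. So by Lemma~\ref{lem:integral}, $\rho(J)=0$ for every divisible $J$. On the other hand, if $e\in R$ then $P_i(e)\in\cQ_0$, so $\rho_i(e)\equiv e$ for all $i$. Hence $\rho(J)=J+\Lambda$ for $J\In R$. It follows that every divisible $J\In R$ lies in $\Lambda$.

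\emph{Step 4: Removing the modulus.}
Let $Z:=\bigcup\cQ_0\supseteq R$. By Step~3, each divisible $J\In R$ can be written as
\[
J=\sum_{Q\in\cQ_0}\Phi_QQ+N\sum_{e\in Z}m_ee
\]
with integers $0\le\Phi_Q<N$ and $m_e$. By Step~1, $|m_e|=O(M)$.

Apply Lemma~\ref{lem:greedy} to the single edges of $Z$, with $\eta=O(M\theta)$ and $\alpha=\Omega(1)$. We obtain $(f+r)$-sets $X_e\supseteq e$ for $e\in Z$ such that the $r$-graphs $\binom{X_e}r-e$ are pairwise edge-disjoint and their union has maximum degree $O(M\theta n)$. In particular, each $r$-set lies in at most two of the $X_e$. Let $\cQ$ consist of $\cQ_0$ and all copies inside the sets $X_e$. Then~\ref{gen1} still holds, and~\ref{gen2} follows from~\eqref{eq:decode}.
\end{proof}

\section{Absorbers}\label{sec:absorbers}

The aim of this section is to prove the following.

\begin{lemma}[Absorbing lemma]\label{lem:absorb}
Let $G$ be a $\xi$-host and let $R\In G$ satisfy $\Delta(R)\le2\theta n$. Then there is an $r$-graph $A$ with $R\In A\In G$ and $\Delta(A)\le\sqrt\theta\,n$ such that $A-J$ is decomposable for every divisible $J\In R$. In particular, $A$ is decomposable.
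\end{lemma}

\subsection{Flowers and trades}

\begin{defin}[flower]
A \emph{flower} consists of a copy $Q$, its \emph{centre}, and for each $e\in Q$ a copy $P_e$ having $e$ as an edge, its \emph{petal at $e$}. We require that $Q$ and the $r$-graphs $P_e-e$ are pairwise edge-disjoint. We also regard the flower as the $r$-graph $H:=\bigcup_{e\in Q}P_e\supseteq Q$.
\end{defin}

The vertex sets of the petals may overlap in any way, and $e$ may play any role in $P_e$. A flower has $k^2$ edges and at most $(k+1)f$ vertices.

Given a field $\bF$, a \emph{lift} of an edge $e\in H$ is a set $\{(v,x_v):v\in e\}$ with $x\in\bF^e$. We identify $v$ with $(v,0)$, so that $e$ is one of its own lifts.

\begin{lemma}[Trade lemma]\label{lem:trade}
There is a finite field $\bF$, depending only on $f$, with the following property. For every flower $H$ with centre $Q$ there is an $r$-graph $T\supseteq H$ on $V(H)\times\bF$, consisting of lifts of edges of $H$, such that both $T-Q$ and $T-H$ are decomposable.
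\end{lemma}

\begin{proof}
Let $\bF$ be a large finite field of characteristic $2$. Choose distinct $a_v\in\bF$ for $v\in V(H)$ so that, for each $v$, the elements
\[
\mu_{v,e}:=\prod_{u\in e\sm\{v\}}(a_v-a_u)^{-1}\qquad(v\in e\in H)
\]
are linearly independent over $\bF_2$. To see that this is possible, regard the $a_u$ as indeterminates. For fixed $v$, the $\mu_{v,e}$ are distinct monomials in the algebraically independent elements $(a_v-a_u)^{-1}$, so every non-empty sum of them is a non-zero rational function. There are boundedly many such sums, all of bounded degree, so a random choice of the $a_u$ works.

Fix a non-zero $\bF_2$-linear map $\tau\colon\bF\to\bF_2$. Give the lift of $e$ defined by $x\in\bF^e$ the \emph{label} $\tau(\sum_{v\in e}x_v\mu_{v,e})$. We need two properties of these labels.
\begin{enumerate}[label=(\alph*)]
\item\label{laba} If $g\in\bF[z]$ has degree less than $r$ and $x_v=g(a_v)$ for all $v\in e$, then the label is $\tau(g_{r-1})$, where $g_{r-1}$ is the coefficient of $z^{r-1}$ in $g$.
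\item\label{labb} For any prescribed labels of the edges of $H$, there is $y\in\bF^{V(H)}$ whose restriction to each edge has the prescribed label.
\end{enumerate}
Property~\ref{laba} is Lagrange's interpolation formula. For~\ref{labb}, fix $v\in e\in H$. The maps $x\mapsto\tau(x\mu_{v,e'})$ with $v\in e'\in H$ are linearly independent over $\bF_2$, because the $\mu_{v,e'}$ are. So some $y$ supported on $v$ has label $1$ on $e$ and label $0$ on all other edges. Sums of such vectors give~\ref{labb}.

For a copy $P\In H$ and a map $\kappa$ from its edges to $\bF_2$, let $P[\kappa]$ consist of the lifts of each $e\in P$ that have label $\kappa(e)$. We claim that $P[\kappa]$ is decomposable. Take $y$ as in~\ref{labb} for the labels $\kappa$. Every polynomial $g$ of degree less than $r$ with $\tau(g_{r-1})=0$ gives a copy of $F$, namely the image of $P$ under
\[
v\mapsto(v,\,y_v+g(a_v)).
\]
By~\ref{laba}, this copy lies in $P[\kappa]$. Conversely, a lift $x$ of $e$ with label $\kappa(e)$ determines a unique $g$ of degree less than $r$ with $g(a_v)=x_v-y_v$ for all $v\in e$, and $\tau(g_{r-1})=0$ by~\ref{laba}. This proves the claim. If $\kappa=0$ we may take $y=0$, and then $P$ itself belongs to the decomposition.

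Let $T$ consist of all lifts of the edges of $Q$, together with the lifts with label $0$ of the other edges of $H$. Write $1_e$ for the map which is $1$ on $e$ and $0$ elsewhere. Then
\[
T=Q[0]+\sum_{e\in Q}P_e[1_e]=Q[1]+\sum_{e\in Q}P_e[0].
\]
The first expression gives a decomposition of $T$ which contains $Q$. The second gives one which contains all the petals.
\end{proof}

The degrees in $T$ may be much larger than $h$. However, $T$ lies in a blow-up of $H$, so we can embed it by Erd\H{o}s's convexity argument~\cite{Er}.

\begin{lemma}\label{lem:embed}
Let $G$ be a $\xi$-host, let $H$ be a flower with centre $Q$, and let $w:=(|\bF|-1)|V(H)|$. Then $H$ has $\Omega(n^w)$ extensions $E\In G$ with $w$ new vertices such that both $E$ and $E+H-Q$ are decomposable.
\end{lemma}

\begin{proof}
Call $z\in V^{V(H)}$ \emph{good} if $(e\sm U)\cup\{z_v:v\in U\}\in G$ for every $e\in H$ and every non-empty $U\In e$. Choose distinct $z_v\notin V(H)$ one at a time. Each must lie in at most $2^{r-1}k^2\le h$ sets of the form $G(S)$. So by~\ref{H1}, a random $z$ is good with probability $\Omega(1)$.

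Let $m:=|\bF|-1$ and choose vertices $z_{v,x}\in V$ independently at random, for $v\in V(H)$ and $x\in\bF\sm\{0\}$. Consider the event that $(z_{v,x_v})_{v\in V(H)}$ is good for every choice of non-zero $x_v$. By Jensen's inequality, replacing one coordinate by $m$ independent samples and requiring goodness for all of them takes a probability $\beta$ to at least $\beta^m$. Applying this to each coordinate in turn shows that our event has probability $\Omega(1)$. With probability $1-O(1/n)$, the $z_{v,x}$ are distinct and lie outside $V(H)$.

When both events hold, the map which fixes $V(H)$ and sends $(v,x)$ to $z_{v,x}$ embeds $T-H$ into $G$, where $T$ is as in Lemma~\ref{lem:trade}. Its image $E$ is an extension of $H$, and $E+H-Q$ is isomorphic to $T-Q$. Each $E$ arises from $O(1)$ such maps.
\end{proof}

\subsection{Proof of the Absorbing lemma}
Take $\cQ$ from Lemma~\ref{lem:generate}, and let $m=O(M)$ be an integer which bounds all the $|\Phi_Q|$. Put $W:=m\sum_{Q\in\cQ}Q$. The point of this multigraph is that for every divisible $J\In R$,
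\begin{equation}\label{eq:positive}
W+J=\sum_{Q\in\cQ}(m+\Phi_Q)Q
\end{equation}
is a sum of copies with non-negative coefficients. The multiplicities in $W+R$ are $O(M^2)$, and $\Delta(W+R)=O(M^3\theta n)$.

\emph{Step 1: Petals.}
For each $r$-set $e$ we choose $(W+R)_e$ copies $P$ with $e\in P$ and $P-e\In G$, and call them the \emph{petals at $e$}. By Fact~\ref{fact:count}\ref{count3} and Lemma~\ref{lem:greedy}, we can do this so that the $r$-graphs $P-e$ are edge-disjoint from each other and from $R\cup\bigcup\cQ$, and their union $A_1$ satisfies $\Delta(A_1)=O(M^3\theta n)$.

\emph{Step 2: Trades.}
Consider all flowers formed by a centre $Q\in\cQ$ and one of the chosen petals at each edge of $Q$. Each centre has $O(M^{2k})$ flowers. An edge of one of these flowers lies in $\bigcup\cQ$ or in a unique petal, so it belongs to flowers with only $O(M)$ different centres. Hence, summing over all these flowers,
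\[
\Delta\Big(\sum_HH\Big)=O(M^{2k+1}\cdot M^3\theta n)=O(\theta^{3/5}n).
\]
By Lemmas~\ref{lem:embed} and~\ref{lem:greedy}, we can choose for each flower $H$ an extension $E_H\In G$ as in Lemma~\ref{lem:embed}, so that the $E_H$ are edge-disjoint from each other and from $R+A_1$, and their union $A_2$ satisfies $\Delta(A_2)=O(\theta^{3/5}n)$. Let $A:=R+A_1+A_2$. Then $R\In A\In G$ and $\Delta(A)\le\sqrt\theta\,n$.

\emph{Step 3: Absorbing.}
Let $J\In R$ be divisible. Cover each $e\in R-J$ by one of the petals at $e$. Exactly $(W+J)_e$ petals now remain at each $r$-set $e$. By~\eqref{eq:positive}, we can partition the remaining petals into flowers, with $m+\Phi_Q$ flowers centred at each $Q\in\cQ$. For each flower $H$ in this partition, with centre $Q$, decompose $E_H+H-Q$. For every other flower $H$, decompose $E_H$. Every edge of $A-J$ has now been covered exactly once, and no other edge has been used.\qed

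\section{Proof of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}
Choose $\nu$ with $\gamma\ll\nu\ll\xi,1/f$.

\emph{Step 1: The absorber.}
Let $R$ be the intersection of $G$ with a $\theta$-random $r$-graph. By Chernoff's bound, Fact~\ref{fact:count}\ref{count3} and Lemma~\ref{lem:conc}, we can fix $R$ so that $\Delta(R)\le2\theta n$ and
\begin{equation}\label{eq:reserve}
\text{every $r$-set $e$ lies in $\Omega(\theta^{s-1}n^{f-r})$ $f$-sets $Y$ with $\tbinom Yr-e\In R$.}
\end{equation}
Take $A$ from Lemma~\ref{lem:absorb}. Let $\cU_0$ be the family of $f$-sets which contain at least two edges of $A$. By Fact~\ref{fact:count}\ref{count1}, each $r$-set lies in $o(n^{f-r})$ of them. We save these $f$-sets for the end of the proof.

\emph{Step 2: The first $\lambda-1$ rounds.}
For $j=0,\dots,\lambda-1$ we construct a set $\cF_j$ of copies in $G$, and an $r$-graph $D_j\In G-A$ with $\Delta(D_j)\le\gamma n$, such that
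\begin{enumerate}[label=(\alph*)]
\item\label{rounda} $\sum_{Q\in\cF_j}Q=jG+D_j$;
\item\label{roundb} the vertex sets of the copies in $\cF_j$ are distinct and not in $\cU_0$, and each $r$-set lies in at most $(s+2)j$ of them.
\end{enumerate}
Let $\cU_j$ consist of these vertex sets and the members of $\cU_0$. By~\ref{roundb}, each $r$-set lies in $O(\gamma n^{f-r})$ members of $\cU_j$.

Start with $\cF_0$ and $D_0$ empty. Given $\cF_j$ with $j<\lambda-1$, apply Lemma~\ref{lem:nibble} to $G-D_j$ and $\cU_j$, and let $L$ be the leftover. By Fact~\ref{fact:count}\ref{count3}, each $e\in L$ lies in $\Omega(n^{f-r})$ $f$-cliques of $G$ which are not in $\cU_j$ and were not used by the nibble. By Lemma~\ref{lem:greedy} with $\eta=2\sqrt\theta$, we can choose one such clique $Y_e$ for each $e\in L$, so that the $r$-graphs $\binom{Y_e}r-e$ are edge-disjoint from each other and from $A\cup L$, and their union has maximum degree at most $\gamma n$. In particular, each $r$-set lies in at most one $Y_e$.

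Take a copy $Q_e$ on $Y_e$ with $e\in Q_e$, and put $D_{j+1}:=\sum_{e\in L}(Q_e-e)$. Let $\cF_{j+1}$ consist of $\cF_j$, the copies from the nibble, and the $Q_e$. Then~\ref{rounda} and~\ref{roundb} hold for $j+1$.

\emph{Step 3: The last round.}
Apply Lemma~\ref{lem:nibble} to $G-A-D_{\lambda-1}$ and $\cU_{\lambda-1}$, and let $L$ be the leftover. By~\eqref{eq:reserve} we can apply Lemma~\ref{lem:greedy} to the edges of $L$, with $\eta=n^{-\zeta}=\theta^{2s}$ and $\alpha=\Omega(\theta^{s-1})$. This gives $f$-sets $Y_e\supseteq e$ for $e\in L$ such that the $r$-graphs $\binom{Y_e}r-e$ are edge-disjoint subgraphs of $R$. Take a copy $Q_e$ on $Y_e$ with $e\in Q_e$, and put $J:=\sum_{e\in L}(Q_e-e)\In R$.

The copies chosen so far sum to $\lambda G-A+J$. Since $\lambda G$ and $A$ are divisible, so is $J$. Hence $A-J$ has an $F$-decomposition, and after adding it we have covered every edge of $G$ exactly $\lambda$ times.

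It remains to check that the copies are distinct. The copies $Q_e$ of the last round and those which decompose $A-J$ are pairwise edge-disjoint. Their vertex sets lie in $\cU_0$, since $s\ge3$ and $k\ge2$. All other copies have distinct vertex sets outside $\cU_0$.\qed

\subsection{Proofs of Theorems~\ref{thm:typical} and~\ref{thm:mindeg}}
There are only finitely many $F$ on $f$ vertices. So by Theorem~\ref{thm:main}, it is enough to check in each case that $G$ is a $\xi$-host. Put $p:=1$ in the case of Theorem~\ref{thm:mindeg}, and let
\[
d:=\frac{p^{s-1}}{(f-r)!},\qquad\sigma:=\frac{p^K}{2f!},\qquad\xi:=\frac{p^h}{2f!}.
\]
The error allowed in~\ref{H2} is then
\begin{equation}\label{eq:error}
2^{-r-1}r!\,\sigma=\frac{p^K}{2^{r+2}s\,(f-r)!}.
\end{equation}
We count the cliques containing a given edge by adding vertices one at a time. Each new vertex must lie in at most $K$ sets of the form $G(S)$. The total number of these conditions is $s-1$ for an $f$-clique and $K-1$ for an $(f+r)$-clique.

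\begin{proof}[Proof of Theorem~\ref{thm:typical}]
We may assume that $c=p^K/(8h)$, so that $fc\le1/16$. Typicality gives~\ref{H1}. It also shows that each edge lies in at least $((1-c)^f-o(1))p^{K-1}n^f/f!\ge\sigma n^f$ $(f+r)$-cliques, and in $(1\pm2fc)dn^{f-r}$ $f$-cliques. As $fs\le K^2$, the error $2fcd$ is at most~\eqref{eq:error}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mindeg}]
Each set $G(S)$ misses at most $n/(4h)$ vertices, which gives~\ref{H1}. Each edge lies in at least $(1-K/(4h))n^f/f!\ge\sigma n^f$ $(f+r)$-cliques, and in $(1\pm s/(4h))dn^{f-r}$ $f$-cliques. As $s\le K$, the error $sd/(4h)$ is at most~\eqref{eq:error}.
\end{proof}

\end{document}
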